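\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\bits}{\{-1,1\}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle\alpha\rangle}

\title{Bounded Independence Fools Degree-$d$ Threshold Functions:\\
Optimal Error and Polynomial Dependence on the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every $O_d(1/\eps^2)$-wise independent distribution on
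$\bits^n$ fools all degree-$d$ polynomial threshold functions with error $\eps$.
For each fixed $d$ this is optimal up to a constant factor. For $d=2$ it improves
the bound $\wt O(1/\eps^9)$ of Diakonikolas, Kane and Nelson (FOCS 2010).

We also prove that $\poly(d/\eps)$-wise independence suffices. This gives
explicit generators for degree-$d$ threshold functions on the hypercube with seed
length $\poly(d/\eps)\cdot\log n$.

Both results use a restriction lemma that we derive from the recent resolution of
the Gotsman--Linial conjecture. The first proof builds sandwiching polynomials
from approximations to the complex powers $|p|^{-\alpha}$. The second recovers
the value of $p$ at a pseudorandom point by interpolating along a random walk.
\end{abstract}

\section{Introduction}

A degree-$d$ \emph{polynomial threshold function} (PTF) is a function
$f=\sgn(p)$ on $\bits^n$, where $p$ is a real polynomial of degree at most $d$
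and $\sgn(0)=1$. Let $\mu$ be the uniform distribution on $\bits^n$. A
distribution $\nu$ is \emph{$k$-wise independent} if any $k$ of its coordinates
are uniform, and it \emph{$\eps$-fools} $f$ if $|\E_\nu f-\E_\mu f|\le\eps$. We
study the least $k=k(d,\eps)$ such that, for all $n$, every $k$-wise independent
distribution $\eps$-fools every degree-$d$ PTF.

Diakonikolas et al.~\cite{DGJSV} proved $k(1,\eps)=\wt O(\eps^{-2})$, and
Diakonikolas, Kane and Nelson~\cite{DKN} proved $k(2,\eps)=\wt O(\eps^{-9})$. For
higher degree, Kane~\cite{Kane11} obtained bounds in which the exponent of
$1/\eps$ is exponential in $d$.

\smallskip\noindent\textbf{Our Results.} Our first theorem determines
$k(d,\eps)$ up to a constant factor for every fixed degree.

\begin{theorem}\label{thm:main}
For every $d\ge1$ there is a constant $C_d$ such that, for $0<\eps<1$, every
$\lceil C_d/\eps^2\rceil$-wise independent distribution on $\bits^n$ $\eps$-fools
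all degree-$d$ PTFs.
\end{theorem}

The matching lower bound is standard. For odd $n$, the uniform distribution on
$\{x:\prod_ix_i=1\}$ is $(n-1)$-wise independent, and it shifts the mean of
majority by $2^{1-n}\binom{n-1}{(n-1)/2}=\Theta(n^{-1/2})$. In particular
$k(2,\eps)=\Theta(\eps^{-2})$.

Our constant $C_d$ is at least exponential in $d$. A different argument shows
that exponential dependence is not needed.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C$ such that, for $d\ge1$ and $0<\eps\le1/2$,
every $\lceil(d/\eps)^C\rceil$-wise independent distribution on $\bits^n$
$\eps$-fools all degree-$d$ PTFs.
\end{theorem}

Since $k$-wise independent bits can be generated from $O(k\log n)$ random
bits~\cite{ABI}, we obtain explicit pseudorandom generators (PRGs) with seed
lengths $O_d(\eps^{-2}\log n)$ and $\poly(d/\eps)\log n$.

The natural conjecture is $k(d,\eps)=O(d^2/\eps^2)$. We do not prove it, nor the
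weaker bound $\poly(d)/\eps^2$, and we have not tried to optimize the exponent in
Theorem~\ref{thm:poly}.

\smallskip\noindent\textbf{Motivation and Related Work.}
Kane~\cite{Kane11} conjectured the bound $O(d^2/\eps^2)$ for Gaussian inputs.
Diakonikolas and Kane~\cite{DK} recently proved $\wt O(d^2/\eps^2)$ in that
setting, and sketched how to remove the logarithms in $1/\eps$. Their proof uses
the finite propagation speed of a wave equation, and the fact that the
derivatives of $p$ at a typical Gaussian point are not much larger than $|p|$.
The latter fails on the hypercube, where flipping one bit of a typical point can
change $|p|$ by an arbitrarily large factor. Dealing with such jumps is the main
work of this paper.

Among PRGs designed specifically for PTFs on the hypercube, Meka and
Zuckerman~\cite{MZ} achieve seed length $(d/\eps)^{O(d)}\log n$, and
Kane~\cite{Kane12} achieves $O_d(\eps^{-O(1)}\log n)$. For $d=2$, Kane and
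Rao~\cite{KR} achieve subpolynomial dependence on $1/\eps$, which bounded
independence alone cannot match. Seed length $\poly(d/\eps)\log n$ was known for
Gaussian inputs~\cite{OST,KM} but, as far as we know, not for the hypercube.

Apart from textbook facts, we use one external result: the bound $8d\sqrt n$ on
the average sensitivity of PTFs, from a recent preprint of OpenAI~\cite{OAI}. It
is stated as Theorem~\ref{thm:GL}.

\section{Notation}

Polynomials are multilinear, $q=\sum_T\widehat q(T)x^T$. We write $q^{=l}$,
$q^{\le l}$, $q^{>l}$ for the parts of the indicated degrees, and
$\partial_Fq=\sum_{T\supseteq F}\widehat q(T)x^{T\setminus F}$. The \emph{weight}
of a set of monomials is the sum of their squared coefficients. Norms and
expectations are under $\mu$ unless stated otherwise, and $\|q\|_L$ is the $L^2$
norm under the uniform distribution on a set $L$. The \emph{relative variance} of
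$q$ is
\[ a(q)=\Var[q]/\|q\|_2^2,\qquad a(0)=0 . \]

For $u\subseteq[n]$, let $x^u$ be $x$ with the coordinates in $u$ flipped, and
let $q^u(x)=q(x^u)$. The subcube $\{x^u:u\subseteq S\}$ is denoted $x+S$, and
$\Av_Sq(x)$ is the average of $q$ over it. We write $S\sim\theta$ when $S$
contains each coordinate independently with probability $\theta$. Leaves of a
decision tree are identified with subcubes, and $L(x)$ is the leaf containing
$x$. When fooling $\sgn(p)$ we assume, after adding a small positive constant,
that $p$ has no zero on $\bits^n$.

\section{Overview of our proofs}

This section is informal. Both proofs start from the fact that $p$ is nearly
constant, relative to its own size, on all but a $\poly(d)\sqrt\theta$ fraction
of the subcubes $x+S$ with $S\sim\theta$. An average over $S$ of functions that
are constant on these subcubes has Fourier tails that decay exponentially beyond
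degree $1/\theta$. This gives good approximations under $\mu$. The difficulty is
to show that they still describe $p$ under $\nu$.

\subsection{Inverting $|p|$}
For Theorem~\ref{thm:main} we look for polynomials $s_\alpha$ with
$|p|^\alpha s_\alpha\approx1$ in $L^2(\mu)$. Suitable integrals of
$\big||p|^\alpha s_\alpha-1\big|^2$ over $\alpha$ then give sandwiching
polynomials in the sense of Bazzi~\cite{Bazzi}. Fourier truncation produces such
$s_\alpha$ only where $|p|$ is not far below $\|p\|_2$, so smaller values are
handled by a decision tree. Doing this once would lose a logarithm. We therefore
recurse on subcubes, taking care that neither the degrees nor the discarded
measure accumulate over the levels of the recursion.

\subsection{Decoding the value of $p$}
That approach cannot give Theorem~\ref{thm:poly}. Let $p=\delta+\sum_iT_i$, where
the $T_i$ are $2^d$ conjunctions of width $d$ on disjoint variables. As
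$\delta\to0$, an approximate inverse of $p$ yields a nonzero polynomial that
vanishes whenever some $T_i=1$, and this forces degree $2^d$.

Instead we construct weights $\psi$ concentrated where $p$ has a prescribed size.
With a tilde denoting truncation to low degree, we show that
$p\approx\wt{p\psi}/\wt\psi$ under $\nu$ wherever $\wt\psi$ is not tiny. This is
first proved after heavy noise has been added to $\nu$. The noise is then removed
in small steps, using the identity $p=p^u+(p-p^u)$ and induction on the degree.
The idea is that of local correction of polynomials (see, e.g.,~\cite{BSS}), with
the extra constraint that $p$ must keep its size along the way.

\smallskip\noindent\textbf{Organization.} Section~\ref{sec:restrict} proves the
restriction lemma. Sections~\ref{sec:tree} and~\ref{sec:fixed} prove
Theorem~\ref{thm:main}. Sections~\ref{sec:smooth} and~\ref{sec:poly}, which do
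not depend on those two, prove Theorem~\ref{thm:poly}. The known facts that we
use are collected in Appendix~\ref{sec:facts}.

\section{A restriction lemma for polynomials}\label{sec:restrict}

The following theorem is in the line of the restriction lemmas of
Kane~\cite{Kane13} and of Kabanets, Kane and Lu~\cite{KKL}. We need both the
exact power of $\theta$ and the polynomial dependence on $d$.

\begin{theorem}\label{thm:restrict}
If $p$ has degree at most $d$ and $0<\theta\le1$, then
$\E_{x,\,S\sim\theta}\,a(p|_{x+S})=O(d^5\sqrt\theta)$.
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{lem:partition}
For any partition of the cube, with $P(x)$ the part containing $x$, we have
$\E_x\,a(q|_{P(x)})\le5a(q)$.
\end{lemma}
\begin{proof}
Assume $q\ne0$ and $a(q)\le1/5$. Let $\bar q=\E q$ and $e=\|q-\bar q\|_P$. Then
$a(q|_P)\le4e^2/\bar q^2$. This is trivial if $e\ge|\bar q|/2$, and otherwise
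$\|q\|_P\ge|\bar q|/2$. Averaging gives the bound $4a(q)/(1-a(q))$.
\end{proof}

For an indexed family $\mathcal U$ of disjoint sets, let $q_{x,\mathcal U}(z)$,
for $z\in\bits^{\mathcal U}$, be the value of $q$ after multiplying the
coordinates of $x$ in each $u\in\mathcal U$ by $z_u$. If $q$ has degree at most
$d$, this has degree at most $d$ in $x$, and also in $z$.

\begin{lemma}\label{lem:hash}
Let $q$ have degree at most $d$, and form $\mathcal U$ by placing each coordinate
independently in one of $r=10^4d^3$ sets at random. Then
$a(q)=O(\E_{x,\mathcal U}\,a(q_{x,\mathcal U}))$.
\end{lemma}
\begin{proof}
For any function $h$ we have
$\E_{x,\mathcal U}(\E_zh_{x,\mathcal U})^2=\sum_T\pi_T\widehat h(T)^2$, where
$\pi_T$ is the probability that every set meets $T$ evenly. A union bound over
perfect matchings of $T$ gives $\pi_T\le(|T|/r)^{|T|/2}$, which is at most
$d^{-|T|}$ when $|T|\le2d$. Also $\pi_T\le1/r$ for $T\neq\emptyset$.

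Let $g=q-\E q$, $v=\|g\|_2^2>0$ and $Y=\E_zg_{x,\mathcal U}^2$. Then $\E Y=v$,
and by Fact~\ref{fact:hyper},
\[ \E Y^2\le\|T_{1/\sqrt d}\,(g^2)\|_2^2\le\|g\|_{2+2/d}^4\le e^4v^2 . \]
By Paley--Zygmund, $Y\ge v/2$ with probability at least $0.004$. By Markov's
inequality, each of the bounds $(\E_zg_{x,\mathcal U})^2\le v/4$ and
$\E_zq_{x,\mathcal U}^2\le1000\|q\|_2^2$ fails with probability at most $0.001$.
When all three hold, $a(q_{x,\mathcal U})\ge a(q)/4000$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:restrict})]
Write $\varphi(\theta)$ for the expectation. By considering $p+\delta$ with
$\delta\to0$, we may assume that $p$ has no zeros. Let $r$ be as above, let $m$
be an integer to be chosen, and suppose $m\theta\le1/2$. Choose $mr$ disjoint
sets, each coordinate independently entering each given set with probability
$\theta/r$. Arrange them in groups $\mathcal U_1,\dots,\mathcal U_m$ of size $r$,
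and let $\mathcal U$ be the whole family.

For a function $V$ of $z$, let $I_i(V)$ be the fraction of its weight on
monomials that involve group $i$. Thus
$I_i(p_{x,\mathcal U_i})=a(p_{x,\mathcal U_i})$. Enlarge $\mathcal U_i$ to
$\mathcal U$ one set at a time. When $u$ is added to $\mathcal W$, the new value
of $I_i$ is a convex combination of $I_i(V)$ and $I_i(V')$, where
$V=p_{x,\mathcal W}$ and $V'=p_{x^u,\mathcal W}$. So $I_i$ changes by at most the
angle between $V$ and $V'$. This angle equals
$\pi\Pr_G[\sgn\langle G,V\rangle\ne\sgn\langle G,V'\rangle]$ for a standard
Gaussian vector $G$ (random projections are used similarly in~\cite{KM}). For
fixed $G$ and $\mathcal W$, the function $\sgn\langle G,p_{x,\mathcal W}\rangle$
is a degree-$d$ PTF of $x$, and $u$ is a random subset of the unused coordinates
of rate at most $2\theta/r$. By Corollary~\ref{cor:GL}, the expected angle is
$O(d\sqrt{\theta/r})$. Hence
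\[ \E\,a(p_{x,\mathcal U_i})\le\E\,I_i(p_{x,\mathcal U})+O(md\sqrt{r\theta}). \]
Each monomial involves at most $d$ groups, so
$\sum_iI_i(p_{x,\mathcal U})\le d\,a(p_{x,\mathcal U})$. The orbits under
flipping members of $\mathcal U$ partition each subcube $x+\bigcup\mathcal U$, so
$\E\,a(p_{x,\mathcal U})\le5\varphi(m\theta)$ by Lemma~\ref{lem:partition}.
Applying Lemma~\ref{lem:hash} on $x+\bigcup\mathcal U_i$ and averaging over $i$,
we get
\[ \varphi(\theta)\le C\Big(\frac dm\,\varphi(m\theta)+md\sqrt{r\theta}\Big) \]
for an absolute constant $C$. Take $m=\lceil4C^2d^2\rceil$. The supremum $\Phi$
of $\varphi(\theta)/\sqrt\theta$ is finite because $\varphi(\theta)\le n\theta$.
It satisfies $\Phi\le\max\{\sqrt{2m},\,\Phi/2+Cmd\sqrt r\}$, so $\Phi=O(d^5)$.
\end{proof}

\section{A decision tree lemma}\label{sec:tree}

In this section and the next, all constants may depend on $d$. Define
\[ J_S(q,x)=\Big(\sum_{F\subseteq S}\partial_Fq(x)^2\Big)^{1/2},\qquad
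\ell_S(q,x)=1-\frac{q(x)^2}{J_S(q,x)^2},\qquad
\Lambda_\theta(q)=\E_{x,\,S\sim\theta}\,\ell_S(q,x), \]
with $\ell_S=0$ when $J_S=0$. Both $J_S$ and $\ell_S$ are nondecreasing in $S$,
and they involve only the values of $q$ on $x+S$. Also, $J_S$ is a seminorm in
$q$, and $\E J_{[n]}^2=\sum_T2^{|T|}\widehat q(T)^2$.

The main theorem of this section plays the role that the regularity lemma
of~\cite{DSTW} plays in~\cite{DKN}. It is important that the exponent $3/4$
exceeds $1/2$.

\begin{theorem}\label{thm:tree}
For every $d\ge0$ there is a constant $B\ge0$ with the following property. For
every $q$ of degree at most $d$ and every $r\ge2$, there is a decision tree of
depth $O(r)$ such that
\begin{equation}\label{eq:loud}
\Pr_{S\sim1/r}\big[J_S(q,x)\ge r^{-B}\|q\|_{L(x)}\big]\ge2^{-d}
\end{equation}
for all $x$ outside an exceptional set of measure $O(r^{-3/4})$. Moreover,
\begin{equation}\label{eq:smallball}
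\Pr_x\big[|q(x)|<\tfrac12r^{-B}\|q\|_{L(x)}\big]=O(r^{-1/2}).
\end{equation}
\end{theorem}

We first restate Theorem~\ref{thm:restrict} in terms of $\Lambda$.

\begin{lemma}\label{lem:Lambda}
If $q$ has degree at most $d$, then $\Lambda_1(q)=\Theta(a(q))$ and
$\Lambda_\theta(q)=O(\sqrt\theta)$.
\end{lemma}
\begin{proof}
Let $\mathcal E=J_{[n]}^2-q^2$, so that $\ell_{[n]}=\mathcal E/(\mathcal E+q^2)$
and $\Var[q]\le\E\mathcal E\le2^d\Var[q]$. If $0<a(q)\le1/2$, then
$\Lambda_1\le\Pr[|q|<|\E q|/2]+4\E\mathcal E/(\E q)^2=O(a(q))$. Conversely,
$\mathcal E$ is a sum of squares of polynomials of degree at most $d$, so
$\|\mathcal E\|_2\le3^d\E\mathcal E$. By the Paley--Zygmund and Markov
inequalities, with probability $\Omega(1)$ we have $\mathcal E\ge\Var[q]/2$ and
$q^2=O(\|q\|_2^2)$. This proves the first claim. The second follows by applying
the first on each subcube $x+S$ and using Theorem~\ref{thm:restrict}.
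\end{proof}

The next lemma is the inductive step.

\begin{lemma}\label{lem:core}
Let $d\ge1$, and assume Theorem~\ref{thm:tree} for degree $d-1$, with constant
$B'$. There are constants $C_0,B_0$ with the following property. Let $q$ have
degree at most $d$, let $g_D$ be the part of $q^{=d}$ that avoids the variables
in $D$, and put
\[ m=\lceil C_0r\rceil,\qquad h=\min_{|D|\le dm}\|g_D\|_2,\qquad t=r^{-B_0}h . \]
Call $x$ \emph{quiet} if $\Pr_{S\sim1/r}[J_S(q,x)\ge t]<2^{-d}$. Then the quiet
points have measure $O(r^{-3/4})$.
\end{lemma}
\begin{proof}
We may assume that $h>0$ and that $r$ is large. Let $c=9^{-d}/2$ and
$\eta=c/20$.

\smallskip\noindent\textbf{Finding disjoint blocks.} Let $\rho=m^{2d+2}$. For
$i=1,\dots,m$, put $D=F_1\cup\dots\cup F_{i-1}$, choose $F_i$ to maximize
$\rho^{|F|}\|\partial_Fg_D\|_2^2$, and let $g_i=\partial_{F_i}g_D$. The $F_i$ are
disjoint and have size at most $d$. By maximality,
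$\|g_i\|_2^2\ge\rho^{-d}h^2$ and $\|\partial_vg_i\|_2^2\le\|g_i\|_2^2/\rho$ for
every variable $v$. For $S\sim\theta$ with $\theta\ge1/m$, the weight of $g_i$ on
monomials inside $S$ has mean at least $\theta^d\|g_i\|_2^2$. Its variance is at
most $\sum_v\|\partial_vg_i\|_2^4\le d\|g_i\|_2^4/\rho$. So this weight is at
least $\frac12\theta^d\|g_i\|_2^2$ with probability at least $1-4d/m^2$.

If some $F_i$ is empty, then no point is quiet once $B_0\ge d$, since $J_S^2$ is
at least the weight of $q^{=d}$ inside $S$. Otherwise pick $v_i\in F_i$ and let
$q_i=\partial_{v_i}q$. Color the variables randomly with $m$ colors, and let
$V_i$ consist of $F_i$ and the variables of color $i$ outside $\bigcup_lF_l$.
Deleting $\bigcup_lF_l$ removes at most a $dm/\rho$ fraction of the weight of
$g_i$. Hence, for some coloring and all $i$, the degree-$d$ monomials $x^T$ of
$q$ with $F_i\subseteq T\subseteq V_i$ have weight at least
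$h_1^2=\frac14(m\rho)^{-d}h^2$. These coefficients are unchanged when variables
outside $V_i$ are fixed. So by Fact~\ref{fact:hyper}, conditioned on any values
outside $V_i$,
\begin{equation}\label{eq:block}
\Pr[|q|\ge h_1/2]\ge c\qquad\text{and}\qquad\Pr[|q_i|\ge h_1/2]\ge c .
\end{equation}
Choose $B_0\ge d$ so that $t\le r^{-2B'-4}h_1$.

Following Meka, Nguyen and Vu~\cite{MNV} (see also~\cite{Greb}), we deduce that
\begin{equation}\label{eq:LO}
\Pr[|q|<h_1/2]=O(r^{-1/2})\quad\text{on every subcube that fixes at most $m/2$
variables.}
\end{equation}
Indeed, this event is described by a PTF of degree $2d$, and at least $m/2$
blocks $V_i$ are entirely free. By~\eqref{eq:block}, resampling such a block
takes any given point out of the event with probability at least $c$. Now apply
the first part of Corollary~\ref{cor:GL}.

\smallskip\noindent\textbf{Passing to derivatives.} Call $x$ \emph{$i$-quiet} if
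$\Pr_{S\sim1/(2r)}[J_S(q_i,x)\ge t]<2^{1-d}$. A quiet $x$ is $i$-quiet for at
least a $1-\eta$ fraction of the $i$. To see this, let $S\sim1/r$ contain
independent sets $S_1,S_2\sim1/(2r)$. If the claim fails and $C_0\ge2/\eta$, then
with probability at least $1/2$ the set $S_1$ contains a $v_i$ for which $x$ is
not $i$-quiet. In that case $J_S(q,x)\ge J_{S_2}(q_i,x)$, so $x$ is not quiet.

Apply Theorem~\ref{thm:tree} to $q_i$ twice, with parameters $\sqrt r$ and $2r$,
to get a shallow tree and a deep tree. Take $C_0$ so large that their depths sum
to at most $m/2$. Let $Y_i$ be the union of the shallow leaves on which $q_i$ has
norm at most $r^{2B'+2}t$. Let $Z_i$ be the union of the deep leaves on which it
has norm at most $(2r)^{B'}t$. A quiet point has $|q(x)|<t$, and is of one of two
kinds: either it is $i$-quiet and outside $Y_i$ for at least an $\eta$ fraction
of the $i$, or it lies in $Y_i$ for at least a $1-2\eta$ fraction.

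\smallskip\noindent\textbf{Points of the first kind.} By~\eqref{eq:loud}, the
$i$-quiet points outside $Z_i$ have measure $O(r^{-3/4})$. On $Z_i$ we have
$|q_i|\le r(2r)^{B'}t$, except on measure $r^{-2}$. By~\eqref{eq:smallball},
outside $Y_i$ we have $|q_i|>r(2r)^{B'}t$, except on measure $O(r^{-1/4})$. So
$\mu(Z_i\setminus Y_i)=O(r^{-1/4})$. This set is a disjoint union of subcubes to
which~\eqref{eq:LO} applies, so its points with $|q|<t$ have measure
$O(r^{-3/4})$. By Markov's inequality over $i$, the points of the first kind have
measure $O(r^{-3/4})$.

\smallskip\noindent\textbf{Points of the second kind.} Choose $i_1,i_2,\dots$
independently and uniformly, and let
$P_l=\Pr[x\in Y_{i_1}\cap\dots\cap Y_{i_l}]$. For $l=O(\log r)$, the first $l$
shallow trees read at most $m/2$ variables of $x$. So with probability at least
$1/2$ they read none in $V_{i_{l+1}}$, and then~\eqref{eq:block} applies to
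$q_{i_{l+1}}$. Since $\Pr[x\in Y_i,\ |q_i|\ge h_1/2]\le r^{-2}$ for every $i$, we
get $P_{l+1}\le(1-c/2)P_l+r^{-2}$. Thus $P_l=O(r^{-2})$ for
$l=\lceil4c^{-1}\ln r\rceil$. A point of the second kind lies in all $l$ sets
with probability at least $(1-2\eta)^l\ge1/r$. So these points have measure
$O(1/r)$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:tree})]
A point that satisfies~\eqref{eq:loud} and lies in the event
of~\eqref{eq:smallball} has $\E_S\,\ell_S(q,x)\ge2^{-d-1}$.
So~\eqref{eq:smallball} follows from~\eqref{eq:loud} and Lemma~\ref{lem:Lambda}.

We prove~\eqref{eq:loud} by induction, the case $d=0$ being trivial. Query the
set $D$ that attains $h$ in Lemma~\ref{lem:core}. On each resulting subcube
$q=g_D+q'$ with $\deg q'<d$, and we continue with the tree for $q'$. Declare $x$
exceptional if it is quiet, if it is exceptional for $q'$, or if
$J_{[n]}(g_D,x)$ or $\|g_D\|_{L(x)}$ exceeds $rh$. These points have measure
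$O(r^{-3/4})$.

For any other $x$, let $h'=\|q'\|_{L(x)}$. If $h'\ge2r^{B'+1}h$, then
$\|q\|_{L(x)}\le2h'$, and with probability at least $2^{1-d}$ we have
$J_S(q,x)\ge r^{-B'}h'-rh\ge r^{-B'}h'/2$. Otherwise
$\|q\|_{L(x)}\le3r^{B'+1}h$, and we use that $x$ is not quiet. In both cases
\eqref{eq:loud} holds with $B=B_0+B'+3$.
\end{proof}

\section{Fooling constant-degree threshold functions}\label{sec:fixed}

In this section $\alpha$ ranges over the strip $0\le\re\alpha\le3$, and
$\la=1+|\alpha|$. A \emph{family of degree $K$} is a polynomial $s_\alpha(x)$ of
degree at most $K$ whose coefficients are entire functions of $\alpha$.

\begin{theorem}\label{thm:invert}
Let $p$ have degree at most $d$ and no zeros, and let $k\ge1$. There is a family
of degree $O(k)$ with
$\big\||p|^\alpha s_\alpha-1\big\|_2=O(\la^7k^{-1/4})$.
\end{theorem}

Theorem~\ref{thm:main} follows by taking $k=\Theta(\eps^{-2})$ and applying the
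next lemma.

\begin{lemma}\label{lem:sandwich}
Let $p$ be as above, and suppose that a family of degree $K$ satisfies
$\big\||p|^\alpha s_\alpha-1\big\|_2^2\le\eta\la^{14}$. Then $(2K+6d)$-wise
independence $O(\eta)$-fools $f=\sgn(p)$.
\end{lemma}
\begin{proof}
Let $u_\alpha=|p|^\alpha s_\alpha$. Let $\omega$ be the harmonic measure of the
strip $0<\re\alpha<3$ at the point $2$, and let $\omega'$ be that of
$\frac12<\re\alpha<\frac32$ at the point $1$. Both have exponentially decaying
densities, while $u_\alpha(x)$ grows at most polynomially for each $x$. So the
Poisson formula gives
\begin{align*}
Q:=\int|u_\alpha-1|^2\,d\omega
 &=1-2p^2\,\re s_2+\int p^{2\re\alpha}|s_\alpha|^2\,d\omega,\\
f\int|u_\alpha-1|^2\,d\omega'
 &=f-2p\,\re s_1+\int p^{2\re\alpha}|s_\alpha|^2\,d\omega'=:f-P .
\end{align*}
Here $2\re\alpha\in\{0,6\}$ in the first line and $2\re\alpha\in\{1,3\}$ in the
second. Hence $P$ and $Q$ are polynomials of degree at most $2K+6d$, and
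$\E Q=O(\eta)$.

Fix $x$. The subharmonic function $|u_\alpha-1|^2$ is at most its Poisson
integral $H$ on the larger strip. By Harnack's inequality,
$|f-P|\le H(1)\le CH(2)=CQ$ for an absolute constant $C$. Thus
$P-CQ\le f\le P+CQ$, and both bounds have the same expectation under $\nu$ as
under $\mu$.
\end{proof}

We prove Theorem~\ref{thm:invert} by recursion. Fix a smooth nondecreasing
function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For a
\emph{floor} $\tau>0$ put $\chi_\tau(w)=\chi(|w|/\tau)$, and put $\chi_0=1$. When
$q$ and $\alpha$ are understood, write
\[ \|e\|_{[\tau]}=\big\|\max(|q|,\tau)^{\re\alpha}\,e\big\|_2 . \]
This norm is nondecreasing in $\tau$. The recursion ends with a Taylor expansion.

\begin{lemma}\label{lem:taylor}
If $q$ has degree at most $d$ and no zeros, and $\tau\ge0$, there is a family of
degree $6d$ with
$\|s_\alpha-\chi_\tau(q)|q|^{-\alpha}\|_{[\tau]}=O(\la^7\Lambda_1(q)^{7/2})$.
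\end{lemma}
\begin{proof}
If $a(q)>1/2$, take $s_\alpha=0$. Otherwise rescale so that $\E q=1$, and let
$z=q-1$. Let $s_\alpha$ be the Taylor polynomial of order $6$ of
$\chi_\tau(w)|w|^{-\alpha}$ at $w=1$, evaluated at $q$. If $\tau>2$, then
$s_\alpha=0$, and the weighted error at a point is $\chi_\tau(q)\le|z|^7$. If
$\tau\le2$, the first seven derivatives are $O(\la^7)$ on $[\frac12,\frac32]$. So
the weighted error is $O(\la^7|z|^7)$ where $|z|\le\frac12$, and
$O(\la^7|z|^9)$ elsewhere. Now use $\|z\|_2^2\le2a(q)$, Fact~\ref{fact:hyper} and
Lemma~\ref{lem:Lambda}.
\end{proof}

Let $C_1$ be a large constant, and let $R$ be a constant that is large in terms
of $C_1$. Until the end of the proof of Lemma~\ref{lem:recursion}, implied
constants depend on neither. Put $r_0=k$ and $r_{j+1}=\sqrt{r_j}$, and let $j^*$
be the first index with $r_{j^*}\le R$. Set $\Sigma=4C_1R^{1/4}$ and
$\kappa_{j^*}=\gamma_{j^*}=C_1$, and for $j<j^*$ set
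\[ \kappa_j=(1+2r_j^{-0.1})\kappa_{j+1},\qquad\gamma_j=C_1\Sigma\,r_j^{-0.3}. \]
For large $R$ we have $\kappa_j\le2C_1$ and
$1+\sum_j\gamma_jr_j^{1/4}\le\Sigma$.

\begin{lemma}\label{lem:recursion}
Let $0\le j\le j^*$ and $\tau\ge0$, and let $q$ have degree at most $d$ and no
zeros. There is a family of degree $\kappa_jr_j$ of the form
$s_\alpha=(\chi_\tau(q)-\lambda)|q|^{-\alpha}+e_\alpha$, where $\lambda$ is a
function with $0\le\lambda\le\chi_\tau(q)$, and
\begin{align}
\E\lambda&\le2^{d+1}\,\E_{x,\,S\sim1/r_j}\big[\chi_\tau(q(x))\,\ell_S(q,x)\big],
\label{eq:discard}\\
\|e_\alpha\|_{[\tau]}&\le\la^7\sum_{i=j}^{j^*}\gamma_i\,\Lambda_{r_i/r_j}(q)^{1/2}.
\label{eq:remainder}
\end{align}
Consequently,
\begin{equation}\label{eq:total}
\|s_\alpha-\chi_\tau(q)|q|^{-\alpha}\|_{[\tau]}=O(\Sigma\la^7r_j^{-1/4}).
\end{equation}
\end{lemma}
\begin{proof}
Since $\|\lambda|q|^{-\alpha}\|_{[\tau]}^2\le\E\lambda$, the
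bound~\eqref{eq:total} follows from the other two and Lemma~\ref{lem:Lambda}. We
use downward induction on $j$, and write $r=r_j$. If $j=j^*$ or
$\Lambda_1(q)\le r^{-0.1}$, use Lemma~\ref{lem:taylor} with $\lambda=0$. So
assume $r>R$ and $\Lambda_1(q)>r^{-0.1}$. Any error of norm
$O(\Sigma\la^7r^{-0.35})$ is then covered by the term $i=j$
of~\eqref{eq:remainder}.

Apply Theorem~\ref{thm:tree} with parameter $r^{0.9}$. On a leaf $L$, put
\[ \tau'=\max\{\tau,\ r^{-2B-1}\|q\|_L\},\qquad
\pi=\chi_\tau(q)-\chi_{\tau'}(q)\ge0 . \]
We approximate $\chi_{\tau'}(q)|q|^{-\alpha}$ and $\pi|q|^{-\alpha}$ separately
on $L$, and add the results.

\smallskip\noindent\textbf{Values above the new floor.} Let $S\sim r^{-1/2}$ be a
set of free variables of $L$. Apply the induction hypothesis with floor $\tau'$
on each subcube $x+S$ of $L$. This gives functions $s^S_\alpha$, $\lambda^S$,
$e^S_\alpha$ on $L$, where $s_\alpha^S$ has degree at most $\kappa_{j+1}\sqrt r$
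in the variables of $S$. Our approximation is $G^{\le K}$, where
\[ G=\E_S\,s^S_\alpha,\qquad K=(1+r^{-0.1})\kappa_{j+1}r . \]
It contributes $\E_S\lambda^S$ to $\lambda$, and $\E_Se^S_\alpha-G^{>K}$ to
$e_\alpha$.

A random subset of $S$ of rate $\theta$ is a random set of free variables of rate
$\theta r_{j+1}/r_j$, and $\ell$ is monotone in the set. Averaging over the
leaves, we see that $\E_S\lambda^S$ satisfies~\eqref{eq:discard} with
$\chi_{\tau'}$ in place of $\chi_\tau$. In the same way, by Minkowski's
inequality, $\E_Se^S_\alpha$ is bounded by the terms $i>j$
of~\eqref{eq:remainder}.

It remains to bound $G^{>K}$ on $L$. By~\eqref{eq:total},
$\tau'^{\,\re\alpha}\|s^S_\alpha\|_2=O(\Sigma\la^7)$. For $l>K$,
Lemma~\ref{lem:average} and the Chernoff bound therefore give
\[ \tau'^{\,\re\alpha}\|G^{=l}\|_2=O(\Sigma\la^7)\exp(-r^{-0.7}l/16). \]
By H\"older's inequality and Fact~\ref{fact:hyper},
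\[ \|q^3G^{=l}\|_2\le\|q^3\|_{4l+2}\|G^{=l}\|_{2+1/l}
=O(l^{3d/2})\,\|q\|_L^3\,\|G^{=l}\|_2 . \]
Also $(\max(|q|,\tau')/\tau')^{\re\alpha}\le1+|q/\tau'|^3$ and
$\|q\|_L\le r^{2B+1}\tau'$. Summing over $l>K\ge r$, we obtain
$\|G^{>K}\|_{[\tau']}=O(\Sigma\la^7/r)$.

\smallskip\noindent\textbf{Values below the new floor.} If $\tau'=\tau$, then
$\pi=0$. Otherwise apply Theorem~\ref{thm:tree} to $q|_L$ with parameter $r$.
Call a leaf $L'$ of this second tree \emph{low} if $\|q\|_{L'}\le4r^B\tau'$. At
least half of the points of a low leaf have $|q|\le8r^{-B-1}\|q\|_L$. So
by~\eqref{eq:smallball} for the first tree, the low leaves have total measure
$O(r^{-0.45})$ in the whole cube.

On a low leaf, apply the induction hypothesis with floors $\tau$ and $\tau'$, and
subtract the two families. By~\eqref{eq:total}, the result approximates
$\pi|q|^{-\alpha}$ on that leaf with error $O(\Sigma\la^7r^{-1/8})$. We put this
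error in $e_\alpha$. Its norm over the whole cube is
$O(\Sigma\la^7r^{-0.35})$.

On the other leaves we use the zero polynomial. On the exceptional set of the
second tree we put the error in $e_\alpha$, where it has norm $O(r^{-3/8})$. At
the remaining points we add $\pi$ to $\lambda$. If $\pi(x)>0$ at such a point,
then $|q(x)|\le2\tau'$, whereas $J_S(q,x)\ge4\tau'$ with probability at least
$2^{-d}$ over $S\sim1/r$. Hence $\E_S\,\ell_S(q,x)\ge2^{-d-1}$. So this part of
$\lambda$ satisfies~\eqref{eq:discard} with $\pi$ in place of $\chi_\tau(q)$.

\smallskip
Adding the two parts proves~\eqref{eq:discard} and~\eqref{eq:remainder}. The
second part has degree $O(r)+2C_1\sqrt r\le K$. Including the first tree, the
total degree is $O(r^{0.9})+K\le\kappa_jr$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:invert})]
Take $q=p$, $j=0$ and $\tau=0$ in~\eqref{eq:total}.
\end{proof}

\section{Smooth functions under bounded independence}\label{sec:smooth}

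From here on all constants are absolute. Fix $0<\theta<1$. Call a function
\emph{basic} if it has the form $\E_{S\sim\theta}\,g_S$, where $|g_S|\le1$ and
$g_S$ does not depend on the variables in $S$. For $s>0$ put
\[ \|G\|_{(s)}^2=\sum_T(1+\theta s)^{|T|}\,\widehat G(T)^2 . \]
Multiplication by a basic function increases $1/s$ by only one.

\begin{lemma}\label{lem:product}
If $F$ is basic, then $\|FG\|_{(s/(1+s))}\le\|G\|_{(s)}$.
\end{lemma}
\begin{proof}
Let $b=\sqrt{1+s}$ and $s'=s/(1+s)$, and let $T_b^S$ multiply the monomial $x^T$
by $b^{|T\cap S|}$. For any $U$, Cauchy--Schwarz on each subcube $x+S$ and then
over $x$ and $S$ gives
\[ \E[FGU]\le\E_S\E_x|\Av_S(GU)|
\le\big(\E_S\|T^S_bG\|_2^2\big)^{1/2}\big(\E_S\|T^S_{1/b}U\|_2^2\big)^{1/2}. \]
The first factor is $\|G\|_{(s)}$. The square of the second is
$\sum_T(1-\theta s')^{|T|}\widehat U(T)^2
\le\sum_T(1+\theta s')^{-|T|}\widehat U(T)^2$. The claim follows by duality.
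\end{proof}

Fix $0<\sigma<1$ and an integer $A\ge2$. Call $G$ \emph{smooth} if
$\sum_Te^{\sigma|T|}\widehat G(T)^2\le e^A$. Let $K=\lceil CA\sigma^{-3}\rceil$
for a large constant $C$, and write $\wt G=G^{\le K}$. Under bounded independence
$\wt G$ need not be close to $G$, but truncation still respects products and
bounds.

\begin{lemma}\label{lem:transfer}
Let $\nu$ be $4K$-wise independent, and let $|F|\le1$.
\begin{itemize}
\item[i.] If $F$, $G$ and $FG$ are smooth, then
$\E_\nu|\wt F\wt G-\wt{FG}|\le e^{-A}$.
\item[ii.] If $F,F^2,\dots,F^A$ are smooth, then
$\Pr_\nu[|\wt F|>2]\le2^{-A}+2Ae^{-A}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $K_1=\lceil5A/\sigma\rceil$ and $G_1=G^{\le K_1}$. The part of a smooth
function above degree $K_1$ has norm at most $e^{-2A}$. By H\"older's inequality,
Fact~\ref{fact:hyper} and the choice of $K$,
\[ \|F^{>K}G_1\|_2\le\sum_{l>K}\|F^{=l}\|_{2+\sigma/2}\|G_1\|_{2+8/\sigma}
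\le e^A(10/\sigma)^{K_1/2}\sum_{l>K}e^{-\sigma l/4}\le e^{-2A}. \]
So $\wt FG_1-\wt{FG}=(FG)^{>K}-F^{>K}G_1-FG^{>K_1}$ has norm at most $3e^{-2A}$.
It has degree at most $2K$, so its $L^2$ norm under $\nu$ is the same. Likewise
$\E_\nu|\wt F(\wt G-G_1)|\le\|\wt F\|_2\|\wt G-G_1\|_2\le e^{-2A}$. This
proves~(i).

For (ii), let $u_j=\wt{F^j}$, so that $u_0=1$. By (i), except with probability
$2Ae^{-A}$ we have $|u_{j+1}-\wt Fu_j|\le1/2$ for all $j<A$. If also $|\wt F|>2$,
then $|u_A|\ge(3/2)^A$. Since $\E_\nu u_A^2\le1$, this has probability at most
$2^{-A}$.
\end{proof}

The last lemma of this section will let us replace a basic function by one that
has exactly low degree in a sparse random set of variables.

\begin{lemma}\label{lem:kernel}
Let $0<\theta_0\le\theta/9$. There are real numbers $c(U,S)$, vanishing when
$|U\setminus S|>A$, such that every function $h$ on subsets of $[n]$ satisfies
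\[ \E_{U\sim\theta_0}\Big(\sum_Sc(U,S)h(S)-\E_{S\sim\theta}h(S)\Big)^2
\le4^{-A}\,\E_{S\sim\theta}\,h(S)^2 . \]
\end{lemma}
\begin{proof}
For $z\in\mathbb C$ put
\[ \xi_i=\theta+z(1-\theta)\frac{\one_{i\in U}-\theta_0}{1-\theta_0},\qquad
H(z)=\sum_Sh(S)\prod_{i\in S}\xi_i\prod_{i\notin S}(1-\xi_i). \]
Then $H(0)=\E h$. For $|z|\le3$, the $\xi_i$ are independent with mean $\theta$
and $\E|\xi_i-\theta|^2\le\theta(1-\theta)$. Expanding $h$ in the $\theta$-biased
Fourier basis therefore gives $\E_U|H(z)|^2\le\E h^2$. By Cauchy's estimate, the
$j$th Taylor coefficient of $H$ at $z=1$ has $L^2$ norm at most
$2^{-j}(\E h^2)^{1/2}$. Define $\sum_Sc(U,S)h(S)$ to be the Taylor polynomial of
order $A$ at $1$, evaluated at $0$. This gives the stated error. For $i\in U$ we
have $1-\xi_i=(1-\theta)(1-z)$, so sets with $|U\setminus S|>A$ do not
contribute.
\end{proof}

\section{Fooling threshold functions of large degree}\label{sec:poly}

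In this section we prove Theorem~\ref{thm:poly}. We may assume that $\eps$ is
below a small constant, and it suffices to obtain error $O(\eps)$. Let
$\theta=(\eps/d)^{C}$ for a large constant $C$, and set
\[ r=\lceil32d^2\ln(d/\eps)\rceil,\quad M=\lceil\theta^{-1}\ln(9/\theta)\rceil,
\quad N=\lceil\theta^{-4}\rceil,\quad A=N^2,\quad\sigma=\frac\theta{8rA}. \]
Let $K$ be as in Section~\ref{sec:smooth}, and let $k=4K=\poly(d/\eps)$. We call
a quantity \emph{negligible} if it is $e^{-\Omega(N^2)}$.

\subsection{The weights}
As in~\cite{DK}, we split the cube according to the size of $p$. Fix a shift
$\zeta\in[0,1)$. The \emph{labels} are the numbers $t=e^{\eps(j+\zeta)}$ with
$j\in\mathbb Z$, and $Z_t=\{y:t\le p(y)<e^\eps t\}$. For a label $t$ and a set
$R$, let $\omega_R(y)$ be the indicator that
\[ t\le\Av_Rp(y)<e^\eps t\qquad\text{and}\qquad a(p|_{y+R})\le\eps^2 . \]
Then $\|p/t-1\|_{y+R}\le4\eps$ whenever $\omega_R(y)=1$. We suppress $t$ in this
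notation.

Let $\Gamma(s)=1-(1-s)^r$, and let $S\sim\theta$ throughout. Define
$\psi^{(d+1)}_R=\E_S\,\omega_{R\cup S}$. For $l=d,\dots,0$, let $\psi^{(l)}_R$ be
the largest $[0,1]$-valued solution of
\begin{equation}\label{eq:fixed}
\psi=\E_S\big[\psi^{(l+1)}_{R\cup S}\cdot\Gamma(\Av_S\psi)\big].
\end{equation}
The right side is monotone and continuous in $\psi$. So this solution is the
limit of the iteration started at $1$, and it dominates every $[0,1]$-valued
$\psi$ that satisfies~\eqref{eq:fixed} with $\le$. By induction,
\begin{equation}\label{eq:form}
\psi^{(l)}_R=\E_S\,g_S,\qquad 0\le g_S\le\E_{R'}\,\omega_{R'},\qquad
g_S\text{ does not depend on }R\cup S,
\end{equation}
where $R'$ is the union of $R\cup S$ and $d+1-l$ further random sets of rate
$\theta$. In particular these functions are basic. Put
$\psi_t=\psi^{(0)}_\emptyset$. A subcube has at most one label, so
$\sum_t\psi_t\le1$.

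\begin{lemma}\label{lem:mass}
For some shift $\zeta$ there is a set $\mathcal L$ of
$\exp(O(\theta^{-1}\ln(1/\eps)))$ labels such that
$\sum_{t\in\mathcal L}\E\psi_t^2\ge\mu(p>0)-O(\eps)$.
\end{lemma}
\begin{proof}
Let $\Delta_t=\E|\omega_R-\one_{Z_t}|$, where $R$ is the union of $d+2$ random
sets of rate $\theta$. Let $\eta=\E\,a(p|_{y+R})$, which is $O(d^6\sqrt\theta)$
by Theorem~\ref{thm:restrict}. Over a uniform $\zeta$, the numbers $p(y)$ and
$\Av_Rp(y)$ differ in sign or in label with probability at most
$2|p(y)/\Av_Rp(y)-1|/\eps$. So for some $\zeta$,
\[ \textstyle\sum_t\Delta_t=O(\eta/\eps^2+\sqrt\eta/\eps)\le\eps/d . \]

Fix $t$. Write $D(\psi)=\E[\one_{Z_t}(1-\psi)]$ and
$D'(\psi)=\E[(1-\one_{Z_t})\psi]$. Fix also $l\le d$ and $R$, and let
$\phi_S=\psi^{(l+1)}_{R\cup S}$, $\Phi=\E_S\phi_S$ and $\gamma=1/(4d)$. We claim
that
\begin{equation}\label{eq:prune}
D(\psi^{(l)}_R)\le(1+2\gamma)\big(D(\Phi)+D'(\Phi)\big)+(\eps/d)\mu(Z_t).
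\end{equation}
Among all $\psi=\E_Sg_S$ with $0\le g_S\le\phi_S$ and $g_S$ independent of the
variables in $S$, choose one that maximizes $\E(\psi-\gamma)_+-\gamma\E\psi$.
Comparing it with $\Phi$, and using $(\psi-\gamma)_+\le(1-\gamma)\psi$, we get
\[ (1-2\gamma)\mu(Z_t)-(1-\gamma)D(\Phi)-\gamma D'(\Phi)
\le(1-2\gamma)\E\psi\le(1-2\gamma)\big(\mu(Z_t)-D(\psi)+D'(\Phi)\big). \]
Hence $D(\psi)\le(1+2\gamma)(D(\Phi)+D'(\Phi))$. If $g_S>0$ on a subcube $y+S$,
then $\psi>\gamma$ on at least a $\gamma$ fraction of that subcube, since
otherwise lowering $g_S$ there would increase the objective. So
$\Av_S\psi\ge\gamma^2$ wherever $g_S>0$. As $\Gamma(\gamma^2/2)\ge1-\eps/d$, the
function $(1-\eps/d)\psi$ satisfies~\eqref{eq:fixed} with $\le$. This
proves~\eqref{eq:prune}.

Now let $R$ be the union of $l$ random sets. By~\eqref{eq:form},
$\E_RD'(\Phi)\le\Delta_t$, and for $l=d$ also $\E_RD(\Phi)\le\Delta_t$.
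Iterating~\eqref{eq:prune} gives $D(\psi_t)=O(d\Delta_t+\eps\mu(Z_t))$. Therefore
\[ \textstyle\sum_t\E\psi_t^2\ge\sum_t\big(\mu(Z_t)-2D(\psi_t)\big)
\ge\mu(p>0)-O(\eps). \]

Finally, let $b=\lceil\theta^{-1}\ln(1/\eps)\rceil$ and
$\mathcal L=\{t:\E\psi_t>\eps^29^{-b}\}$, so that $|\mathcal L|\le9^b/\eps^2$.
Fact~\ref{fact:hyper} gives
$\|\psi_t^{\le b}\|_2^2\le3^b\|\psi_t\|_{4/3}^2\le3^b(\E\psi_t)^{3/2}$, and
Lemma~\ref{lem:average} gives $\|\psi_t^{>b}\|_2^2\le\eps\E\psi_t$. So the labels
outside $\mathcal L$ contribute at most $2\eps$ to the sum.
\end{proof}

\subsection{Decoding}

\begin{lemma}\label{lem:decode}
Let $t$ be a label and let $y$ be $k$-wise independent. Except with negligible
probability,
\[ |\wt{\psi_t}(y)|\ge e^{-N/2}\quad\Longrightarrow\quad
\Big|p(y)-\wt{p\psi_t}(y)\big/\wt{\psi_t}(y)\Big|\le t/2 . \]
\end{lemma}
\begin{proof}
A \emph{state} is a triple $(l,R,q)$ with $0\le l\le d$, where $q$ is a convex
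combination of functions $\pm(p/t)^u$ with $u\subseteq R$, and every monomial of
$q$ has at most $d-l$ variables outside $R$. For a given state we write
$\psi=\psi^{(l)}_R$.

We first check smoothness. If $R'\supseteq R$, then $\omega_{R'}$ is invariant
under flips in $R$, so $\E[q^2\omega_{R'}]\le\E[(p/t)^2\omega_{R'}]\le4$. Thus
$\E_S\|qg_S\|_2^2\le4$ in~\eqref{eq:form}. Since
$\Pr[\Bin(i,\theta)\le d]\le2^d(1-\theta/2)^i$, Lemma~\ref{lem:average} gives
$\|q\psi\|_{(1/2)}^2\le2^{d+2}$. The same holds with $\psi^{(l+1)}_{R\cup S}$ in
place of $\psi$. By Lemma~\ref{lem:product}, the product of one of these
functions, or of $1$, with at most $2rA$ basic functions is smooth. So is any
average of such products. This covers every use of Lemma~\ref{lem:transfer}
below.

Put $\lambda_m=(16r)^me^{-N}$ and $\delta_m=4^me^{-N}$. Call $y$
\emph{$m$-wrong} for a state if
\[ |\wt\psi(y)|\ge\lambda_m\qquad\text{and}\qquad
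\big|q(y)-\wt{q\psi}(y)/\wt\psi(y)\big|>\delta_m . \]
This event shrinks as $m$ grows. A \emph{noise step} draws $S\sim\theta$ and
flips a uniformly random set $u\subseteq S\setminus R$. Consider a state, an
integer $0\le j\le M$, and a vector $y$ obtained from any $k$-wise independent
vector by $M-j$ independent noise steps. Then $y$ is still $k$-wise independent.
Let $\pi_m$ be the supremum of $\Pr[y\text{ is $m$-wrong}]$ over all such choices
with $(d-l)(M+1)+j\le m$.

\smallskip\noindent\textbf{The case $j=0$.} The set $U$ of coordinates that lie
in none of the $M$ sets $S$ has rate $(1-\theta)^M\le\theta/9$. Given $U$, the
vector $y$ is $k$-wise independent on $R\cup U$, and its other coordinates are
uniform and independent of those. With $g_S$ from~\eqref{eq:form}, put
$\psi^\sharp=\sum_Sc(U,S)g_S$. It has degree at most $A$ in the variables of
$R\cup U$. Applying Lemma~\ref{lem:kernel} at each point of the cube gives
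\[ \E_U\|\psi^\sharp-\psi\|_2^2\le4^{-A},\qquad
\E_U\|q\psi^\sharp-q\psi\|_2^2\le4^{1-A}. \]
So $\psi^\sharp-\wt\psi$ and $q\psi^\sharp-\wt{q\psi}$ have negligible second
moments under $\mu$, on average over $U$. Both have degree at most $K$ in the
variables of $R\cup U$, so they have the same second moments at $y$. Hence there
is a negligible $\xi$ such that, except with negligible probability, both are at
most $\xi$ in absolute value at $y$, and $|\wt{q\psi}(y)|\le\xi^{-1/2}$. If also
$|\wt\psi(y)|\ge\lambda_0$, then $q=q\psi^\sharp/\psi^\sharp$ is within
$O(\xi^{1/2}/\lambda_0^2)\le\delta_0$ of $\wt{q\psi}/\wt\psi$ at $y$. So $y$ is
$0$-wrong with negligible probability.

\smallskip\noindent\textbf{The case $j\ge1$.} Draw a further noise step $(S,u)$,
and put
\[ \phi=\psi^{(l+1)}_{R\cup S},\qquad
\kappa=\frac1r\sum_{i=0}^{r-1}(1-\Av_S\psi)^i,\qquad H=\kappa\,\phi\,\psi^u,\qquad
q'=\frac{q-q^u}2 . \]
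The functions $\phi$, $\psi^u$ and $1-\Av_S\psi$ are basic.
Equation~\eqref{eq:fixed} says that $\psi=r\,\E_{S,u}H$, and so
$\wt\psi=r\,\E_{S,u}\wt H$. Every monomial of $q'$ meets $u$. Thus $q'=0$ if
$l=d$, and otherwise $(l+1,R\cup S,q')$ is a state. Since $\phi^u=\phi$, we have
the exact identities
\begin{equation}\label{eq:exact}
q(y)=q(y^u)+2q'(y),\qquad\wt{q\phi}(y)=\wt{q\phi}(y^u)+2\wt{q'\phi}(y),\qquad
\wt\phi(y)=\wt\phi(y^u).
\end{equation}
Let $\xi=e^{-A/2}$, and call $(y,S,u)$ \emph{good} if all of the following hold.
\begin{itemize}
\item[(a)] At $y$, we have $|\wt\kappa|,|\wt\phi|,|\wt{\psi^u}|\le2$ and
$|\wt H-\wt\kappa\,\wt\phi\,\wt{\psi^u}|\le\xi$.
\item[(b)] At both $y$ and $y^u$, we have
$|\wt{q\psi}\,\wt\phi-\wt{q\phi}\,\wt\psi|\le\xi$.
\item[(c)] The point $y^u$ is not $(m-1)$-wrong for $(l,R,q)$. If $l<d$, the
point $y$ is not $(m-1)$-wrong for $(l+1,R\cup S,q')$.
\end{itemize}
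Given $(S,u)$, both $y$ and $y^u$ are $k$-wise independent. So (a) and (b) fail
with negligible probability by Lemma~\ref{lem:transfer}; in (b), both products
are close to $\wt{q\psi\phi}$. Condition (c) fails with probability at most
$2\pi_{m-1}$. Here we use the parameters $(l,j-1)$ for $y^u$, and, after
conditioning on $(S,u)$, the parameters $(l+1,M)$ for $y$.

Suppose that the triple is good and $|\wt H(y)|>\lambda_m/(2r)$. By (a), both
$|\wt\phi(y)|$ and $|\wt\psi(y^u)|$ are at least $\lambda_{m-1}$. If also
$|\wt\psi(y)|\ge\lambda_m$, then by (b) the ratios $\wt{q\psi}/\wt\psi$ and
$\wt{q\phi}/\wt\phi$ differ by at most $\xi/\lambda_0^2$, at both $y$ and $y^u$.
Together with (c) and~\eqref{eq:exact}, this gives
\[ \big|q(y)-\wt{q\psi}(y)/\wt\psi(y)\big|\le3\delta_{m-1}+2\xi/\lambda_0^2
\le\delta_m . \]
So if $y$ is $m$-wrong, then $|\wt H(y)|\le\lambda_m/(2r)$ for every good triple,
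while $\E_{S,u}|\wt H(y)|\ge\lambda_m/r$. Since $\E\wt H(y)^2\le1$, it follows
that
\[ \frac{\lambda_m}{2r}\Pr[y\text{ is $m$-wrong}]
\le\E\big[|\wt H(y)|\one_{\text{not good}}\big]
\le2\Pr[\text{not good}]+\Pr\big[|\wt H(y)|>2\big]^{1/2}. \]
The last term is negligible by Lemma~\ref{lem:transfer}.

\smallskip
We have shown that $\pi_0\le\xi'$ and $\pi_m\le e^{2N}(\pi_{m-1}+\xi')$, for a
single negligible $\xi'$. Take $m=(d+1)(M+1)$. Then $m\ln(16r)=o(N)$ as
$\theta\to0$. So $\pi_m$ is negligible, $\lambda_m\le e^{-N/2}$ and
$\delta_m\le1/2$. The lemma is the case of the state $(0,\emptyset,p/t)$ with
$j=M$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:poly})]
Let $\nu$ be $k$-wise independent. Take $\mathcal L$ from Lemma~\ref{lem:mass},
and note that $|\mathcal L|=e^{o(N)}$. Put $V=\sum_{t\in\mathcal L}\psi_t^2$ and
$G_t=(p/t-1)\psi_t$. Then $0\le V\le1$, and~\eqref{eq:form} gives
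$\sum_t\|G_t\|_2^2\le16\eps^2$.

Outside an event of negligible probability under $\nu$, the conclusion of
Lemma~\ref{lem:decode} holds for all $t\in\mathcal L$. If it holds and $p(y)<0$,
then for each $t$ either $|\wt{\psi_t}(y)|<e^{-N/2}$ or
$\wt{G_t}(y)/\wt{\psi_t}(y)\le-1/2$. In both cases
$\wt{\psi_t}(y)^2\le e^{-N}+4\wt{G_t}(y)^2$. By Lemma~\ref{lem:transfer},
$\E_\nu|\wt V-\sum_{t\in\mathcal L}\wt{\psi_t}^{\,2}|$ is negligible. Since
$\E_\nu\wt V^2\le\E V\le1$, the excluded event also contributes a negligible
amount to $\E_\nu|\wt V|$. Therefore
\[ \E_\nu[\wt V\one_{p<0}]\le|\mathcal L|e^{-N}+4\sum_t\|G_t\|_2^2
+e^{-\Omega(N^2)}=O(\eps). \]
As $\E_\nu\wt V=\E V$, Cauchy--Schwarz now gives
\[ \E V-O(\eps)\le\E_\nu[\wt V\one_{p>0}]\le\sqrt{\nu(p>0)\,\E V}
\le\tfrac12\big(\nu(p>0)+\E V\big). \]
Hence $\nu(p>0)\ge\E V-O(\eps)\ge\mu(p>0)-O(\eps)$. The same argument for $-p$
gives the reverse inequality.
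\end{proof}

\appendix
\section{Useful facts about polynomials}\label{sec:facts}

Let $T_\rho$ multiply the monomial $x^T$ by $\rho^{|T|}$.

\begin{fact}[Hypercontractivity, {\cite[Chapter 9]{OD}}]\label{fact:hyper}
For $0\le\rho\le1$ and any $h$, we have $\|T_\rho h\|_2\le\|h\|_{1+\rho^2}$. If
$q$ has degree at most $d$ and $s\ge2$, then $\|q\|_s\le(s-1)^{d/2}\|q\|_2$.
Hence, by Paley--Zygmund, $\Pr[|q|\ge\|q\|_2/2]\ge9^{-d}/2$.
\end{fact}

\begin{theorem}[Average sensitivity, \cite{OAI}]\label{thm:GL}
If $d\ge1$ and $f$ is a degree-$d$ PTF on $\bits^m$, then
$\sum_{i=1}^m\Pr_x[f(x)\ne f(x^{\{i\}})]\le8d\sqrt m$.
\end{theorem}

The theorem is stated in~\cite{OAI} for $d\le m$, and is trivial otherwise. The
following consequence is Peres's reduction; see \cite[Section 5.5]{OD}.

\begin{corollary}\label{cor:GL}
Let $f$ be a degree-$d$ PTF. If $u_1,\dots,u_m$ are disjoint, then
$\sum_i\Pr_x[f(x)\ne f(x^{u_i})]\le8d\sqrt m$. If $u\sim\theta$, then
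$\Pr_{x,u}[f(x)\ne f(x^u)]\le12d\sqrt\theta$.
\end{corollary}
\begin{proof}
For the first part, apply Theorem~\ref{thm:GL} to $f_{x,\mathcal U}$ with
$\mathcal U=(u_1,\dots,u_m)$, and average over $x$. For the second, take
$m=\lfloor1/\theta\rfloor$ random disjoint sets, each of rate $\theta$.
\end{proof}

The last lemma is a variant of the argument of Linial, Mansour and
Nisan~\cite{LMN}.

\begin{lemma}\label{lem:average}
Let $G=\E_{S\sim\theta}\,G_S$, where $G_S$ has degree at most $b$ in the
variables of $S$. Then
$\|G^{=l}\|_2^2\le\Pr[\Bin(l,\theta)\le b]\cdot\E_S\|G_S^{=l}\|_2^2$.
\end{lemma}
\begin{proof}
We have $\widehat G(T)=\E_S[\one_{|S\cap T|\le b}\,\widehat{G_S}(T)]$. Apply
Cauchy--Schwarz and sum over $|T|=l$.
\end{proof}

\end{document}
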